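\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\runs}{\mathrm{runs}}
\newcommand{\cost}{\mathrm{cost}}
\newcommand{\load}{\mathrm{load}}
\newcommand{\SCF}{\textsc{SCF}}
\newcommand{\Solve}{\textsc{Solve}}

\title{Capacitated Concave-Cost Flows in Minor-Free Networks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Minimum-cost flow becomes Label-Cover hard once the arcs have both fixed charges and hard capacities. We show that this hardness disappears when the network excludes any fixed minor. For monotone subadditive arc costs and any number of sources and sinks, we give a deterministic $O(\log^7 m\cdot\log D)$-approximation in time $m^{O(\log m)}$, where $m$ is the number of arcs and $D$ is the total demand. We also give an $O(m^\epsilon\log D)$-approximation in polynomial time. Capacities and demands are met exactly. Together with the known hardness, this determines the minor-closed classes that admit a polylogarithmic approximation in quasi-polynomial time for polynomially bounded demands.

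The main ingredient is a structure theorem for flows. Every acyclic integral flow in a minor-free digraph can be written as a \emph{sequence} of paths in which each arc is used, in expectation, during only polylogarithmically many intervals. Such a sequence yields a shallow series-parallel description of the flow, and a recursive greedy algorithm can compete with that description.
\end{abstract}

\section{Introduction}

Economies of scale appear in many flow problems. A pipeline, a cable or a production run has a setup cost that is paid as soon as it is used, and a capacity that cannot be exceeded. The resulting \emph{fixed-charge} and \emph{concave-cost} flow problems are classical in operations research \cite{Zan68,GP90}. They contain knapsack cover, Steiner tree, capacitated facility location and multi-echelon lot sizing.

We study the following common generalization, which we call \emph{Subadditive-Cost Flow} (\SCF). We are given a digraph $G$ with $n$ vertices and $m$ arcs, a source $s$, a sink $t$, and an integer demand $D\ge2$. Each arc $e$ has an integer capacity $u_e$ and a non-decreasing subadditive cost function $\phi_e:\{0,\dots,u_e\}\to\mathbb Q_+$ with $\phi_e(0)=0$, given by a value oracle. The goal is an integral $s$--$t$ flow $f\le u$ of value $D$ that minimizes $\sum_e\phi_e(f_e)$. We assume that the instance is feasible and has no isolated vertices.

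For pure fixed charges, this is single-pair capacitated network design. It has an $O(\min\{m,D\})$-approximation \cite{GG+94}, and an approximation within one plus the size of the largest bond \cite{CFLP00}. Series-parallel networks admit an approximation scheme \cite{KNS+99}. In general graphs, however, a ratio of $2^{\log^{1-\delta}n}$ is hard to achieve \cite{EKS05,CCKK15}, even without directions \cite{CKLN13}. Chakrabarty, Chekuri, Khanna and Korula \cite{CCKK15} asked which special cases of capacitated network design one should turn to if polylogarithmic ratios are impossible in general. They also showed that the LP with knapsack-cover inequalities has gap $\Omega(n)$ already on $K_{2,n}$. We know of no published sub-polynomial ratio even for planar networks. This leads to our question:

\medskip
\centerline{\emph{On which graph classes can flows with fixed charges and hard capacities be approximated well?}}
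\medskip

Minor-closed classes are the natural setting for it. An instance on a minor of a graph can be simulated on the graph itself: give deleted edges capacity $0$, and give contracted edges free arcs of capacity $D$ in both directions.

\subsection{Summary of Our Results}

We introduce \textbf{stable decompositions} of flows (Definition~\ref{def:stable}). These are ordered path decompositions in which each arc enters and leaves the current path only a few times. We show that if the flows of a network are $\kappa$-stable, then \SCF\ can be approximated within $O(\kappa\log^3m\log D)$. Our main technical contribution is that flows in \textbf{every} proper minor-closed class are stable with a polylogarithmic $\kappa$.

Throughout, minors and treewidth refer to the underlying undirected graph, and running times omit a factor polynomial in the input length.

\subsection{Results for Network Design}

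\paragraph{Subadditive-Cost Flow.} Our general result depends only on stability.

\begin{theorem}\label{thm:general}
Consider an instance of \SCF. Suppose that in every orientation of $G$, every acyclic integral $s$--$t$ flow of value at most $2m$ is $\kappa$-stable. Then a deterministic algorithm finds an $O(\kappa\log^3m\log D)$-approximation in time $m^{O(\log m)}$.
\end{theorem}

Our structure theorem (Theorem~\ref{thm:stable}) gives $\kappa=O(\log^4m)$ whenever a minor is excluded.

\begin{theorem}\label{thm:main}
For every fixed $r$, \SCF\ on $K_r$-minor-free digraphs has
\begin{enumerate}
\item[(a)] a deterministic $O(\log^7m\log D)$-approximation in time $m^{O(\log m)}$, and
\item[(b)] for every fixed $\epsilon>0$, a deterministic $O(m^\epsilon\log D)$-approximation in polynomial time.
\end{enumerate}
\end{theorem}

The algorithms do not need an embedding or a decomposition of $G$. The excluded minor is used only in the analysis.

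The hardness of \cite[Section 3]{CCKK15} holds with a polynomially bounded demand. Its reduction takes quasi-polynomial time, so it also rules out quasi-polynomial algorithms. Every minor-closed class other than the class of all graphs excludes some $K_r$, and so we obtain a dichotomy.

\begin{corollary}
Assume $\mathrm{NP}\not\subseteq\mathrm{DTIME}(n^{\mathrm{polylog}\,n})$, and let $\mathcal G$ be a minor-closed class. Then \SCF\ on $\mathcal G$ with polynomially bounded demand has a polylogarithmic approximation in quasi-polynomial time if and only if $\mathcal G$ is not the class of all graphs.
\end{corollary}

\paragraph{Many Sources and Sinks.} Adding two vertices to a $K_r$-minor-free graph gives a $K_{r+2}$-minor-free graph. So we may join $s$ to any number of supply vertices and any number of demand vertices to $t$, and the new arcs may have their own costs and capacities. Theorem~\ref{thm:main} therefore covers fixed-charge transshipment in minor-free networks. It also covers facility location with hard capacities, arbitrary opening costs and splittable demands, where the clients are served through a directed minor-free network with capacities and concave costs.

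\paragraph{Undirected Networks.} Replace each edge by two opposite arcs. Flow in opposite directions can be cancelled without raising the cost, so the same guarantees hold.

\subsection{Stable Decompositions and their Key Properties}

A flow is \emph{acyclic} if its support has no directed cycle.

\begin{definition}[Stable Decomposition]\label{def:stable}
Let $f$ be an acyclic integral $s$--$t$ flow of value $R$. An \emph{ordered decomposition} of $f$ is a sequence $P_1,\dots,P_R$ of $s$--$t$ paths such that each arc $e$ lies on exactly $f_e$ of them. A \emph{run} of $e$ is a maximal interval of indices whose paths all contain $e$, and $\runs(e)$ is the number of runs. The flow is \emph{$\kappa$-stable} if some distribution over ordered decompositions has $\E[\runs(e)]\le\kappa$ for every arc $e$.
\end{definition}

For example, suppose $G$ is planar with $s$ and $t$ on the outer face. Listing non-crossing paths from left to right, as in \cite{FF56}, gives one run per arc. Two properties turn stability into an algorithm.

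\paragraph{Stability and Series-Parallel Plans.} Treat each dyadic interval of indices as a bundle of paths. A bundle travels together along the arcs common to all its paths, and between those arcs it splits into two halves. This describes the flow by a series-parallel expression of logarithmic height, which we call a \emph{plan}. A plan pays for an arc once per occurrence, and each run causes only $O(\log R)$ occurrences.

\paragraph{Plans and Recursive Greedy.} A subproblem of a plan is specified by two vertices and a bundle size. Different subproblems interact only through the capacities. We handle these with exponential prices inside a recursive greedy algorithm. The algorithm's own load raises the price of a feasible plan only slightly, so each level of recursion loses a factor $1+O(1/\log m)$. The output exceeds the capacities by a factor $O(\log^2m)$. We scale it down, augment along it, and repeat in the residual network.

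\subsection{Constructing Stable Decompositions}

The left-to-right order is lost as soon as there are many sources and sinks, even in the plane. Paths then start and end between other paths, and ``to the left of'' need not be acyclic. Vortices and clique-sums add paths that really cross.

Our main idea is to \textbf{slit the surface along the flow}. We draw the flow as non-crossing paths and give them random ranks. Each vertex is cut open only along the highest-priority paths through it, which creates $O(1)$ copies of each arc in expectation. From any vertex we can follow a slit until we meet a path of higher priority, switch to that path, and continue. This makes the radius, and hence the treewidth, logarithmic. Flows of small treewidth can be ordered by eliminating vertices one at a time.

It remains to handle clique-sums. Slitting each piece separately would multiply the number of copies at every level of the decomposition. Runs behave better: when one ordered decomposition is substituted into another, the numbers of runs \emph{add}.

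\section{Stability for Minor-Free Networks}

The main result of this section is the following.

\begin{theorem}\label{thm:stable}
For every fixed $r$, every acyclic integral $s$--$t$ flow of value $R\ge1$ in an $n$-vertex $K_r$-minor-free digraph is $O(\log^4(n+R))$-stable.
\end{theorem}

We (a) treat small treewidth in Section~\ref{sec:tw}; (b) reduce almost-embeddable graphs to that case in Section~\ref{sec:surface}; and (c) compose the pieces in Section~\ref{sec:compose}.

We delete arcs without flow, so all digraphs in this section are acyclic. In particular, every directed walk is a path. For a vertex set $B$, a \emph{$B$-flow} is a non-negative integer function on the arcs that is conserved at every vertex outside $B$. A \emph{listing} of a $B$-flow $f$ has one list of $x$--$y$ paths for each pair $(x,y)\in B^2$, and these lists together use each arc $e$ exactly $f_e$ times. We count the runs of $e$ over all lists. A listing of an $s$--$t$ flow with $B=\{s,t\}$ is just an ordered decomposition.

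We use two observations repeatedly. Concatenating lists creates no new runs. Cutting a list into $p$ consecutive blocks creates at most $p-1$ new runs of any arc.

\subsection{Small Treewidth}\label{sec:tw}

\begin{lemma}\label{lem:tw}
A $B$-flow on an $N$-vertex digraph of treewidth at most $w$ has a listing with $\runs(e)=O((w+|B|)^2\log N)$ for every arc $e$.
\end{lemma}

\begin{proof}
By \cite{BH98}, there is a rooted tree decomposition of width at most $3w+2$ and depth $O(\log N)$. Add $B$ to every bag, and let $W=O(w+|B|)$ be the largest bag size. Assign each arc to one node whose bag contains both of its ends.

We process the nodes bottom-up. At each node we keep one list for every ordered pair of vertices in its bag. First concatenate the children's lists that have the same pair. Then, for each arc $e$ assigned to the node, append $f_e$ copies of the one-arc path $e$. Finally, eliminate in turn each vertex $v\notin B$ for which this is the topmost node containing $v$.

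To eliminate $v$, concatenate the lists ending at $v$ into a sequence $I$, and the lists starting at $v$ into a sequence $O$. All arcs at $v$ have been added, and $v$ is not yet internal to any path. So $|I|=|O|$ by conservation. Join the $i$-th path of $I$ to the $i$-th path of $O$ for every $i$, which creates no new runs. The resulting sequence consists of at most $2W$ blocks, each with a common pair of endpoints. Cut it into these blocks and append each block to the list of its pair.

After the root is processed, all paths have both ends in $B$. An arc starts with one run. It gains at most $2W$ runs per elimination, and only at its own node and that node's ancestors. There are $O(W\log N)$ such eliminations.
\end{proof}

\subsection{Almost-Embeddable Graphs}\label{sec:surface}

A graph $J$ is \emph{$h$-almost-embeddable} if it has a set $A$ of at most $h$ \emph{apices} such that $J-A$ is the union of a graph $J_0$ and at most $h$ vertex-disjoint \emph{vortices} $J_1,J_2,\dots$, with the following properties.
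\begin{itemize}
\item $J_0$ is embedded in a surface of Euler genus at most $h$.
\item The vortices are associated with disjoint closed discs whose interiors avoid $J_0$. The vertices $x_1,\dots,x_b$ of $J_0$ on the boundary of the disc of $J_i$, taken in cyclic order, are exactly the common vertices of $J_0$ and $J_i$.
\item $J_i$ has a path decomposition $X_1,\dots,X_b$ of width at most $h$ with $x_j\in X_j$.
\end{itemize}
We call the $x_j$ \emph{rim} vertices and the other vertices of $J_0$ \emph{inner}. Constants in this subsection depend on $h$.

\begin{lemma}\label{lem:surface}
Let $J$ be an $h$-almost-embeddable digraph with at most $N$ vertices and apex set $A$. Let $f$ be a $B$-flow on $J$ with $B\subseteq A$, in which at most $N$ units enter each vertex. Then $f$ has a random listing with $\E[\runs(e)]=O(\log^3N)$ for every arc $e$.
\end{lemma}

We prove this by constructing a random digraph $H$ of small treewidth whose vertices and arcs are copies of those of $J$.

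\paragraph{Lanes.} Ignore inner vertices without flow. Replace each arc $e$ that has an inner end by $f_e$ \emph{strands} drawn side by side. If the other end of $e$ is an apex, draw short strands with loose ends in a face next to the inner end.

Enlarge every inner vertex to a small disc. Inside it, pair the entering strands with the leaving strands by disjoint \emph{chords}. Such a pairing exists: repeatedly pair an entering and a leaving strand that are cyclically adjacent among the unpaired ones. The strands and chords now form non-crossing curves, which we call \emph{lanes}. Since $J$ is acyclic, each lane is a path that visits each inner vertex at most once. Each of its two ends is a rim vertex or an apex.

\paragraph{Priorities.} Two lanes are \emph{neighbors} if they share an inner vertex. Put in \emph{layer} $1$ all lanes that have an end at a rim vertex. In each connected component of the neighbor relation that has no such lane, put one arbitrary lane in layer $1$ and call it the \emph{seed}. The layer of any other lane is one plus its distance from layer $1$. Thus the layers of neighbors differ by at most one.

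Let $k=\lceil\log_2N\rceil+1$. Give each lane an independent \emph{rank} in $\{1,\dots,k\}$ with $\Pr[\text{rank}\ge j]=2^{1-j}$. A lane has better \emph{priority} than another if its layer is smaller, or if the layers are equal and its rank is larger. The \emph{leaders} at an inner vertex $v$ are all the lanes through $v$ of best priority. Let $\ell_v$ be their number, and put $\ell_v=0$ if $v$ is not inner. The chords of the leaders cut the disc of $v$ into \emph{cells}. Every other chord lies inside one cell.

\paragraph{The graph $H$.} Keep all non-inner vertices and all arcs between them. Suppose a lane $P$ of layer $i$ visits an inner vertex $v$. If $P$ leads at $v$, it uses a private copy $(v,P)$ of $v$. Otherwise it uses the copy $(C,i)$, where $C$ is the cell containing its chord. Each strand now joins two vertices of $H$. Strands of the same arc of $J$ that have the same two ends in $H$ are merged into one arc, whose flow is their number.

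The result is a $B$-flow on $H$, because each lane leaves every copy that it enters. The graph $H$ is acyclic and has at most $N^2+N$ vertices.

\begin{claim}\label{cl:copies}
Each arc of $J$ has at most $26$ copies in $H$ in expectation.
\end{claim}

\begin{proof}
We first show that $\E[\ell_v]\le3$. Let $a\le N$ be the number of lanes through $v$ that have the smallest layer. Write $\pi_j=\Pr[\text{rank}=j]$ and $F_j=\Pr[\text{rank}\le j]$. For $j<k$, the expected number of leaders of rank $j$ is
\[
a\,\pi_jF_j^{a-1}\ \le\ 2\,a\,\pi_{j+1}F_j^{a-1}.
\]
The right side is twice the probability that one of the $a$ lanes has rank $j+1$ and all the others have rank at most $j$. These events are disjoint for different $j$, so the ranks below $k$ contribute at most $2$. Rank $k$ contributes at most $N2^{1-k}\le1$.

Now consider an arc $e=(u,v)$ with an inner end. Call one of its strands \emph{special} if its lane leads at $u$ or at $v$. There are at most $\ell_u+\ell_v$ special strands. Two adjacent non-special strands lie in the same cell at each inner end, since no leader's chord ends between them. So the strands form at most $2(\ell_u+\ell_v)+1$ groups, each either a single special strand or a set of strands with common cells. The lanes using $e$ belong to at most two layers. Hence $e$ has at most $4(\ell_u+\ell_v)+2$ copies.
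\end{proof}

\begin{claim}\label{cl:width}
For every choice of ranks, $H$ has treewidth $O(\log N)$.
\end{claim}

\begin{proof}
Let $H_i$ be the part of $H$ formed by the lanes of layer $i$. Include in $H_1$ also the non-inner vertices and the arcs between them. Only lanes of layer $1$ touch rim vertices, so $H-A$ is the disjoint union of the graphs $H_i-A$. It suffices to bound the treewidth of each of them.

\emph{An auxiliary graph.} A \emph{stretch} is a maximal sequence of consecutive inner vertices of a lane at which that lane leads. We view it as a piece of the lane's curve. Define a graph $\Gamma$ whose nodes are the cells, the stretches, the rim vertices and one new node $\omega$. Its edges are:
\begin{itemize}
\item the strands that have no apex end and do not lie inside a stretch;
\item an edge between each cell and each stretch that has a chord on the cell's boundary;
\item the edges of $J_0$ between rim vertices, the edges $x_jx_{j+1}$ along each vortex, and an edge from $\omega$ to each rim vertex.
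\end{itemize}
Cells and stretches are disjoint connected subsets of the surface. Contracting each of them to a point draws $\Gamma-\omega$ on the surface, with the edges $x_jx_{j+1}$ placed inside the vortex discs. Put a copy of $\omega$ in each vortex disc and identify the copies through at most $h$ handles. This shows that $\Gamma$ has Euler genus at most $3h$.

A seed leads at all of its inner vertices, so it forms a single stretch. The connected component of $\Gamma$ containing this stretch contains neither $\omega$ nor another seed. We call $\omega$ and the seed stretches \emph{roots}.

\emph{Walking to a root.} A stretch has the priority of its lane, and a cell has the priority of the leaders at its vertex. Rim vertices and $\omega$ have layer $0$. We make three observations.
\begin{enumerate}
\item Every cell is adjacent to a stretch of the same priority.
\item Suppose a stretch does not contain all inner vertices of its lane. Then a strand joins it to a cell at a vertex where this lane does not lead. That cell has strictly better priority.
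\item Suppose a stretch contains all inner vertices of its lane. Then the lane has layer $1$, because a lane of layer $i\ge2$ shares a vertex with a lane of layer $i-1$. So the stretch is a root, or it is adjacent to a rim vertex, which is adjacent to $\omega$.
\end{enumerate}
Thus from every node there is a walk to a root along which the priority never gets worse. Until the walk reaches a rim vertex or a root, its priority improves at least once in every two steps.

\emph{One layer.} Fix $i\ge1$ and a component of $\Gamma$. Let $Z_i$ consist of its root and all its nodes of layer at most $i-2$. The walks show that $Z_i$ is connected. Delete the nodes of layer greater than $i$, contract $Z_i$ to a single node, and call the result $\Gamma_i$. Two layers contain at most $2k$ priorities, so $\Gamma_i$ has radius at most $4k+1$.

A connected graph of Euler genus $g$ and diameter $d$ has treewidth less than $(2g+3)(d+1)$ \cite{DMW17}. Hence $\Gamma_i$ has treewidth $O(k)$.

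Lanes of layer $i$ visit only cells of layers $i-1$ and $i$, their own stretches, and, for $i=1$, rim vertices. For $i\ge2$ none of these nodes is in $Z_i$. For $i=1$ the set $Z_i$ is a single node. In both cases the nodes and strands of these lanes form a subgraph of the disjoint union of the graphs $\Gamma_i$ over all components. Each stretch has degree at most two in this subgraph. Expanding the stretches back into paths only subdivides edges and adds pendant paths, so the treewidth remains $O(k)$. For $i\ge2$ the expanded graph is $H_i-A$, and we are done.

\emph{Vortices.} For $i=1$, include in the subgraph also all rim vertices and all edges of $\Gamma$ between them. Take a tree decomposition of width $O(k)$ of the expanded graph. As in \cite{Gro03}, add $X_j$ to every bag that contains $x_j$. The indices $j$ with $v\in X_j$ form an interval, and the corresponding vertices $x_j$ form a path. So the bags containing a vortex vertex $v$ form a subtree. Every vortex edge lies in some $X_j$. We obtain a tree decomposition of $H_1-A$ of width $O(hk)$.
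\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:surface}]
By Claim~\ref{cl:width} and Lemma~\ref{lem:tw}, the flow on $H$ has a listing with $O(\log^3N)$ runs per arc. Map its paths back to $J$. The number of runs of $e$ is at most the total number of runs of its copies. Now apply Claim~\ref{cl:copies}.
\end{proof}

\subsection{Composition along Clique-Sums}\label{sec:compose}

In a tree decomposition, the \emph{adhesion set} of a tree edge is the intersection of its two bags. The \emph{torso} of a node is the graph induced by its bag, with each incident adhesion set made into a clique. We use the Graph Minor Structure Theorem (see also \cite{DMW17}).

\begin{theorem}[\cite{RS03}]\label{thm:RS}
For every $r$ there is an $h$ such that every $K_r$-minor-free graph has a tree decomposition whose adhesion sets have size at most $h$ and whose torsos are $h$-almost-embeddable.
\end{theorem}

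\begin{proof}[Proof of Theorem~\ref{thm:stable}]
Take such a decomposition of the network. We may assume that it has at most $n$ nodes, since merging a bag into an adjacent bag that contains it leaves the torso of the latter unchanged. Assign each arc to one node whose bag contains both of its ends.

A \emph{piece} is a subtree $S$ that is left by at most two tree edges. Let $B_S$ consist of $s$, $t$ and the adhesion sets of those edges, so that $|B_S|\le2h+2$. Let $f_S$ be the restriction of the flow to the arcs assigned to $S$. If a vertex is incident both to such an arc and to an arc assigned elsewhere, it lies in $B_S$. Hence $f_S$ is a $B_S$-flow. We construct a listing of $f_S$ recursively, starting from the whole tree.

\emph{Splitting a piece.} Let $g$ be a centroid of $S$. If at most one edge leaves $S$, let $c=g$. Otherwise consider the path in $S$ between the two nodes at which edges leave, and let $c$ be the node of this path closest to $g$. Every component of $S-c$ is a piece. It either has at most $|S|/2$ nodes, or it contains $g$ and is left by only one edge. In the second case it is split at its centroid in the next step. So the recursion has depth $O(\log n)$.

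\emph{The flow at the center.} Recursively construct a listing for each component $S'$ of $S-c$. Define a digraph $J$ on the bag of $c$ together with $B_S$. It contains the arcs assigned to $c$, with their flows. For each non-empty list $L$ of $x$--$y$ paths in each component, it also contains a \emph{virtual arc} from $x$ to $y$ with flow $|L|$.

The graph $J$ is acyclic, since its arcs represent paths of an acyclic graph. Every vertex has the same net outflow as under $f_S$, so $J$ carries a $B_S$-flow. At most $R$ units enter each vertex.

The set $B_{S'}$ is contained in the union of $B_S$ and the adhesion set between $c$ and $S'$. So every arc of $J$ either is parallel to an edge of the torso of $c$ or has an end in $B_S$. Declare the vertices of $B_S$ to be additional apices, leaving isolated dummy vertices in their former places. Then $J$ is $(3h+2)$-almost-embeddable. By Lemma~\ref{lem:surface}, conditioned on the recursive choices, it has a random listing in which each arc $a$ has $\E[\runs_J(a)]=O(\log^3(n+R))$.

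\emph{Substitution.} Let $a$ be a virtual arc with list $L$. Cut $L$ into $\runs_J(a)$ consecutive blocks whose lengths are the lengths of the runs of $a$. Along each run, replace the successive occurrences of $a$ by the successive paths of the corresponding block. Doing this for every virtual arc gives a listing of $f_S$.

An arc assigned to $c$ keeps its runs from $J$. Now let $e$ be assigned to a component $S'$. Each run of $e$ within a block occupies consecutive positions of one new list. Therefore
\[
\runs_S(e)\ \le\ \runs_{S'}(e)+\sum_{a\text{ virtual arc of }S'}\big(\runs_J(a)-1\big).
\]
The sum has at most $(2h+2)^2$ terms. So each of the $O(\log n)$ levels adds $O(\log^3(n+R))$ to the expected number of runs of $e$. For the whole tree we have $B_S=\{s,t\}$, and the listing is an ordered decomposition.
\end{proof}

\section{Stability implies a Shallow Series-Parallel Plan}

We now convert an ordered decomposition into a form that an algorithm can search for.

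\begin{definition}[Plan]
A \emph{plan of type $(x,y,j)$}, for vertices $x,y$ and an integer $j\ge0$, is a binary tree of one of the following forms:
\begin{itemize}
\item a \emph{leaf} $(e,j)$, where $e$ is an arc from $x$ to $y$;
\item a \emph{series} node whose children are plans of types $(x,z,j)$ and $(z,y,j)$, for some vertex $z$;
\item for $j\ge1$, a \emph{parallel} node whose children are two plans of type $(x,y,j-1)$.
\end{itemize}
The \emph{flow} of the plan sends $2^j$ units along $e$ for each leaf $(e,j)$.
\end{definition}

By induction, a plan of type $(x,y,j)$ sends $2^j$ units from $x$ to $y$. An arc may occur in many leaves, so the network itself need not be series-parallel.

\begin{lemma}\label{lem:plan}
Consider an ordered decomposition of an acyclic flow $f$ of value $R=2^d$. There is a plan of type $(s,t,d)$ whose flow is $f$, whose height is at most $\log_2(Rn)+3d+2$, and in which each arc $e$ occurs in at most $2(d+1)\runs(e)$ leaves.
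\end{lemma}

\begin{proof}
Let $Q$ be a dyadic interval of $2^j$ indices. Suppose that all paths $P_i$ with $i\in Q$ visit $x$ and later $y$. We build a plan of type $(x,y,j)$ for their subpaths from $x$ to $y$. The lemma concerns the case $Q=\{1,\dots,R\}$, $x=s$, $y=t$.

By acyclicity, the arcs common to all these subpaths appear in the same order on each of them. Each common arc $e$ becomes a leaf $(e,j)$. Consider a non-empty gap before, between or after the common arcs, say from $x'$ to $y'$. Gaps occur only for $j\ge1$. The gap becomes a parallel node over the plans built for the two halves of $Q$ between $x'$ and $y'$. We join these leaves and parallel nodes in series, in their order along the paths.

An arc $e$ gets one leaf for each maximal dyadic interval whose paths all contain $e$. These intervals partition the runs of $e$, with at most $2(d+1)$ intervals per run. This shows that the flow of the plan is $f$ and gives the bound on occurrences. The plan has at most $Rn$ leaves.

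It remains to choose the shape of each series composition. Suppose its items have $W_1,W_2,\dots$ leaves, and $W$ leaves in total. By \cite{GM59}, there is an order-preserving binary tree that places item $i$ at depth at most $\log_2(W/W_i)+2$. We claim that the resulting plan has height at most $\log_2W+3j+2$. Indeed, a leaf item has height $0$, and by induction a gap item has height at most $1+\log_2W_i+3(j-1)+2=\log_2W_i+3j$. Adding the depth of the item proves the claim.
\end{proof}

\section{Applications to Approximation Algorithms}

We first show how to find a cheap plan that nearly respects the capacities. Then we use such plans as augmenting flows.

\subsection{Recursive Greedy for Plans}\label{sec:greedy}

Consider a network with $M$ arcs, positive capacities $u_e$ and costs $\phi_e$. Fix an integer $q\ge1$, which is the amount of flow represented by one unit of a plan. We allow only leaves $(e,j)$ with $q2^j\le u_e$. Such a leaf has cost $\phi_e(q2^j)$ and puts load $q2^j/u_e$ on $e$. For a plan $\Pi$, let $\cost(\Pi)$ and the vector $\load(\Pi)$ be the sums over its leaves. We call $\Pi$ \emph{feasible} if $\load(\Pi)\le\mathbf 1$.

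\begin{lemma}\label{lem:greedy}
Let $T\ge1$, and suppose there is a feasible plan $\Pi^*$ of type $(s,t,d)$ and height at most $T$. Then in time $n^{O(T)}$ we can find a plan of the same type with cost at most $6\,\cost(\Pi^*)$ and load at most $4T\ln(3M+1)$ on every arc.
\end{lemma}

\paragraph{Prices.} Fix parameters $\eta\in(0,\frac12]$ and $\lambda>0$. The algorithm maintains a positive price vector $p$ on the arcs. A leaf that puts load $\ell$ on $e$ multiplies $p_e$ by $1+\eta\ell$. Let $p^\Pi$ be the prices after applying all leaves of $\Pi$. Define the \emph{true charge} and the \emph{linearized charge} of $\Pi$ by
\[
\Delta(\Pi\mid p)=\lambda\,\cost(\Pi)+\|p^\Pi\|_1-\|p\|_1,
\qquad
\Lambda(\Pi\mid p)=\lambda\,\cost(\Pi)+\eta\,\langle p,\load(\Pi)\rangle .
\]
The two agree on a single leaf. If the root of $\Pi$ has children $\Pi_1$ and $\Pi_2$, then $\Delta(\Pi\mid p)=\Delta(\Pi_1\mid p)+\Delta(\Pi_2\mid p^{\Pi_1})$, and $\Lambda(\Pi\mid p)=\Lambda(\Pi_1\mid p)+\Lambda(\Pi_2\mid p)$.

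The key fact is that the linearized charge of a feasible plan changes slowly. For a feasible $\Pi'$ and an arbitrary $\Pi$, we have $p^\Pi\ge p$ and $\load(\Pi')\le\mathbf 1$, and so
\begin{equation}\label{eq:smooth}
\Lambda(\Pi'\mid p^\Pi)-\Lambda(\Pi'\mid p)\ =\ \eta\,\langle p^\Pi-p,\load(\Pi')\rangle\ \le\ \eta\,\Delta(\Pi\mid p).
\end{equation}

\paragraph{The algorithm.} The procedure $\Solve(\sigma,\tau,p)$ takes a type $\sigma$, a height bound $\tau$ and prices $p$. It forms the following candidates.
\begin{enumerate}
\item Every allowed leaf of type $\sigma$.
\item If $\tau\ge1$, one candidate for each of the at most $n+1$ ways to split $\sigma$ into types $\sigma_1,\sigma_2$ by a series or parallel node. Its children are $\Pi_1=\Solve(\sigma_1,\tau-1,p)$ and $\Pi_2=\Solve(\sigma_2,\tau-1,p^{\Pi_1})$. The split is skipped if either call fails.
\end{enumerate}
It returns the candidate with the smallest $\Delta(\cdot\mid p)$, and fails if there is no candidate.

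\begin{proof}[Proof of Lemma~\ref{lem:greedy}]
Set $\eta=1/(2T)$ and $\rho_\tau=1/(1-\tau\eta)$. We show by induction on $\tau\le T$ that if $\Pi'$ is a feasible plan of type $\sigma$ and height at most $\tau$, then for every $p$ the call $\Solve(\sigma,\tau,p)$ returns a plan with
\[
\Delta(\cdot\mid p)\ \le\ \rho_\tau\,\Lambda(\Pi'\mid p).
\]
If $\Pi'$ is a leaf, it is itself a candidate and the bound holds. Otherwise its children $\Pi_1',\Pi_2'$ are feasible. Consider the candidate that splits $\sigma$ as $\Pi'$ does. Write $\rho=\rho_{\tau-1}$, $\Delta_1=\Delta(\Pi_1\mid p)$ and $\Delta_2=\Delta(\Pi_2\mid p^{\Pi_1})$. Induction and \eqref{eq:smooth} give
\[
\Delta_1\le\rho\,\Lambda(\Pi_1'\mid p),
\qquad
\Delta_2\le\rho\,\Lambda(\Pi_2'\mid p^{\Pi_1})\le\rho\,\Lambda(\Pi_2'\mid p)+\rho\eta\,\Delta_1 .
\]
Hence $\Delta_1+\Delta_2\le\rho(1+\rho\eta)\Lambda(\Pi'\mid p)$. Since $\rho(1+\rho\eta)\le\rho/(1-\rho\eta)=\rho_\tau$, the induction is complete. Note that $\rho_T=2$.

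Suppose we have a guess $Y>0$ with $Y\ge\cost(\Pi^*)$. Set $\lambda=M/Y$ and start from $p=\mathbf 1$. Then $\Lambda(\Pi^*\mid\mathbf 1)\le M+\eta M\le 3M/2$, so the output $\Pi$ has $\Delta(\Pi\mid\mathbf 1)\le3M$. It follows that $\cost(\Pi)\le3Y$ and that every final price is at most $3M+1$. Since $1+\eta\ell\ge(1+\eta)^\ell$ for $\ell\in[0,1]$, every load is at most
\begin{equation}\label{eq:load}
\frac{\ln(3M+1)}{\ln(1+\eta)}\ \le\ \frac{2\ln(3M+1)}{\eta}.
\end{equation}

To find $Y$, let $c_{\min}$ and $c_{\max}$ be the smallest and largest positive leaf costs. (If there are none, any $Y$ works.) Try every power of two in $[c_{\min}/8,\,2^{T+1}c_{\max}]$, and keep the cheapest output that satisfies \eqref{eq:load}. If $\cost(\Pi^*)>0$, some guess lies between $\cost(\Pi^*)$ and $2\,\cost(\Pi^*)$. If $\cost(\Pi^*)=0$, the smallest guess gives a cost below $c_{\min}$, which must be zero.

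Each call makes at most $2n+2$ recursive calls, and every plan has at most $2^T$ leaves. This gives the running time.
\end{proof}

\subsection{Subadditive-Cost Flow}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
We maintain an integral flow $f\le u$, initially zero. Let $D'\ge1$ be the demand that is still missing. In the residual network, each arc $e$ has a forward copy with capacity $u_e-f_e$ and cost $\phi_e$, and a backward copy with capacity $f_e$ and cost zero. We drop copies of capacity zero and write $u',\phi'$ for the residual capacities and costs.

Let $q=\max\{1,\lfloor D'/2m\rfloor\}$, and let $R=2^d$ be the smallest power of two with $d\ge0$ and $qR\ge D'/4$. Since $q\ge D'/4m$, we have $R\le2m$. Let $T=\lceil\log_2(Rn)\rceil+3d+2=O(\log m)$.

\emph{A good plan exists.} Let $f^*$ be optimal. The difference $f^*-f$ is a residual flow of value $D'$ that uses at most one copy of each arc. On the forward copy of $e$ it sends at most $f_e^*$, so its residual cost is at most $\OPT$. Cancel its cycles and decompose it into at most $m$ paths with integer amounts.

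Round each amount down to a multiple of $q$. This loses nothing if $q=1$, and at most $mq\le D'/2$ otherwise. So at least $D'/2q$ paths of amount $q$ remain. This number is at least $R$: either $R=1$, or $R<D'/2q$ by minimality. Keep $R$ of these paths. In units of $q$, they form an acyclic integral flow $y$ of value $R$ with
\[
qy\le u'\qquad\text{and}\qquad\sum_e\phi'_e(qy_e)\le\OPT .
\]

The flow $y$ is $\kappa$-stable, so one of its ordered decompositions has $\sum_e\phi'_e(qy_e)\runs(e)\le\kappa\,\OPT$. Apply Lemma~\ref{lem:plan} to it. The plan has flow $y$, so it is feasible, and each of its leaves on $e$ costs at most $\phi'_e(qy_e)$. Its height is at most $T$, and its cost is at most $2(d+1)\kappa\,\OPT$.

\emph{Augmenting.} Lemma~\ref{lem:greedy} finds a plan $\Pi$ of cost $O(\kappa\log m)\,\OPT$ and load at most $\beta=O(\log^2m)$, where $\beta\ge1$. Let $z$ be $q$ times the flow of $\Pi$. It is integral, has value $qR\ge D'/4$, and satisfies $z\le\beta u'$.

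The fractional flow $z/\beta$ respects the integer capacities $\min\{z_e,u'_e\}$. So a maximum-flow computation finds an integral flow $z'$ within these capacities of value $\lceil D'/4\beta\rceil\le D'$. We augment $f$ by $z'$.

Since $z'\le z$, monotonicity and subadditivity give $\sum_e\phi'_e(z'_e)\le\cost(\Pi)$. The same two properties show that the augmentation raises the cost of $f$ by at most $\sum_e\phi'_e(z'_e)$.

\emph{Total cost.} Each round multiplies the integer $D'$ by at most $1-1/(4\beta)$. So the demand is met after $O(\beta\log D)$ rounds, at a total cost of
\begin{equation}\label{eq:total}
O(\kappa\,\beta\log m\log D)\cdot\OPT .
\end{equation}
Substituting $\beta=O(\log^2m)$ gives the ratio. Each round takes time $n^{O(T)}=m^{O(\log m)}$.
\end{proof}

Theorem~\ref{thm:main}(a) follows from Theorems~\ref{thm:general} and~\ref{thm:stable}, since $n+R\le4m$. Part (b) replaces Lemma~\ref{lem:greedy} by a polynomial-time version, which we prove in Appendix~\ref{app:poly}.

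\section{Conclusions and Further Directions}

Stable decompositions give polylogarithmic approximations for capacitated flows with subadditive costs on every proper minor-closed class. Several questions remain open. Our polylogarithmic ratio needs quasi-polynomial time, and in polynomial time we reach only $O(m^\epsilon\log D)$. Both ratios contain a factor $\log D$, which is large when demands are exponential. We have no matching lower bound for the exponent of the logarithm. It would also be interesting to find the best possible $\kappa$ in Theorem~\ref{thm:stable}, and to prove that theorem without the Graph Minor Structure Theorem.

\appendix
\section{Further Related Work and Missing Proofs}

\subsection{Further Related Work}

\paragraph{Planar networks.} Uncapacitated concave-cost flow can be solved exactly in planar networks whose terminals lie on a constant number of faces \cite{EMV87}. The complexity of exact optimization on grids is classified in \cite{AHLN16}. Planar digraphs admit polylogarithmic approximations for directed Steiner tree \cite{FM23}, directed Steiner forest \cite{CJ25} and length-constrained variants \cite{CJ26}. These Steiner problems have no capacities.

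\paragraph{Origins of the techniques.} Orders in which every set of a family forms few intervals are known in geometry as spanning paths of low crossing number \cite{CW89}. In our setting the paths themselves must be chosen along with their order. Our layers follow Baker's technique \cite{Bak94}, and our ranks are distributed as in a skip list \cite{Pug90}.

Recursive greedy is due to Chekuri and P\'al \cite{CP05}, and exponential prices for capacities appear in \cite{AAF+97}. Inequality~\eqref{eq:smooth} bounds how much the algorithm's own load raises the marginal cost of a benchmark. It plays the role of the smooth game inequality for potentials with stable gradients \cite{KMS23}, applied at every node of the recursion.

Bamas, Li and Rohwedder \cite{BLR25} give a general randomized method for dynamic programs with packing constraints, with violation $n^\epsilon\,\mathrm{polylog}\,n$ in time $n^{O(1/\epsilon)}$. Lemmas~\ref{lem:greedy} and~\ref{lem:poly} are deterministic results of that kind for our particular recursion, and we include proofs for completeness. The main new contribution of this paper is Theorem~\ref{thm:stable}, which makes such a recursion available.

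\subsection{Finding a Plan in Polynomial Time}\label{app:poly}

\begin{lemma}\label{lem:poly}
Fix $\epsilon\in(0,1)$. In the setting of Lemma~\ref{lem:greedy}, suppose that $n,M\le2m$ and $d,T=O(\log m)$. Then in polynomial time we can find a plan with cost at most $6\,\cost(\Pi^*)$ and load $O(m^{\epsilon/2}\log m)$.
\end{lemma}

\begin{proof}
Let $b=\lceil\frac\epsilon2\log_2m\rceil$, $I=\lceil T/b\rceil=O(1)$ and $\eta=1/(4I2^b)$. Identify a plan with its vector $(\cost,\load)$, and extend $\Lambda$ linearly to all such vectors. Inequality~\eqref{eq:smooth} holds for every vector whose load is at most $\mathbf 1$.

\emph{A relaxation.} A \emph{frame} is a tree of series and parallel nodes of height at most $b$ whose leaves are labeled by types rather than arcs. Let $\mathcal K_0(\sigma)$ be the convex hull of the allowed one-leaf plans of type $\sigma$. For $i\ge1$, define
\[
\mathcal K'_i(\sigma)=\mathrm{conv}\bigcup\big(\mathcal K_{i-1}(\sigma_1)+\dots+\mathcal K_{i-1}(\sigma_l)\big),
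\qquad
\mathcal K_i(\sigma)=\{x\in\mathcal K_i'(\sigma):\load(x)\le\mathbf 1\}.
\]
The union is over all frames of type $\sigma$, and $\sigma_1,\dots,\sigma_l$ are the leaf types of the frame. Cutting a plan at depth $b$ shows by induction that $\mathcal K_i(\sigma)$ contains every feasible plan of type $\sigma$ and height at most $ib$.

Suppose we can minimize linear functions over all the sets $\mathcal K_{i-1}$. A dynamic program over types and heights then finds the best frame, and so minimizes over $\mathcal K_i'(\sigma)$. By the equivalence of optimization and separation \cite{GLS88}, we can also minimize over $\mathcal K_i(\sigma)$. Running times and encoding lengths grow polynomially with each level, and there are $I=O(1)$ levels.

\emph{The algorithm.} At level $0$ with prices $p$, return the leaf of type $\sigma$ with the smallest charge. At level $i\ge1$, find a frame and points $x_a\in\mathcal K_{i-1}(\sigma_a)$ that minimize $\sum_a\Lambda(x_a\mid p)$. This sum is at most the minimum of $\Lambda(\cdot\mid p)$ over $\mathcal K_i(\sigma)$. Then solve the types $\sigma_1,\dots,\sigma_l$ in order at level $i-1$, updating the prices after each one, and insert the results into the frame.

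\emph{Analysis.} We claim that the output has $\Delta(\cdot\mid p)\le e^{i/(2I)}\min_{x\in\mathcal K_i(\sigma)}\Lambda(x\mid p)$. This is clear for $i=0$. For $i\ge1$, let $\rho=e^{(i-1)/(2I)}\le2$, and let $S_a$ be the total true charge of the first $a$ recursive calls. Apply the induction hypothesis to call $a$, with the point $x_a$ and the current prices. Together with \eqref{eq:smooth}, this gives
\[
S_a\ \le\ (1+\rho\eta)\,S_{a-1}+\rho\,\Lambda(x_a\mid p).
\]
Since $l\le2^b$ and $(1+2\eta)^{2^b}\le e^{1/(2I)}$, the claim follows.

At level $I$ the output therefore has $\Delta(\cdot\mid\mathbf 1)\le2\Lambda(\Pi^*\mid\mathbf 1)$. We choose $\lambda$ and bound the cost exactly as in Lemma~\ref{lem:greedy}. By \eqref{eq:load}, the load is $O(2^b\log m)$. The output has at most $2^{Ib}\le2^{T+b}=\mathrm{poly}(m)$ leaves, so the number of calls and the encoding lengths of the prices are polynomial.
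\end{proof}

Using Lemma~\ref{lem:poly} in the proof of Theorem~\ref{thm:general} gives \eqref{eq:total} with $\beta=O(m^{\epsilon/2}\log m)$ and $\kappa=O(\log^4m)$. This proves Theorem~\ref{thm:main}(b).

\end{document}
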